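\documentclass[reqno,12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Chow}{\operatorname{Chow}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Ob}{\operatorname{Ob}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hilb}{\text{-Hilb}}

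\begin{document}
\title{BPS invariants for Calabi-Yau threefolds with a torus action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the genus 0 Gopakumar-Vafa conjecture, in the form proposed by
Katz, for every quasi-projective Calabi-Yau threefold with an action of a
torus. The torus may rescale the volume form. The result is an identity of
virtual classes in the equivariant homology of the Chow variety. It applies
to the crepant resolutions of $\C^3/G$ for all finite $G\subset SL(3,\C)$,
extending a theorem of Bryan and Gholampour for $G\subset SO(3)$. For these
resolutions we show that the BPS invariants differ from weighted Euler
characteristics by an explicit count of positive roots.
\end{abstract}

\section{Introduction}\label{sec:intro}

Gopakumar and Vafa \cite{GV} predicted that the Gromov-Witten invariants of a
Calabi-Yau threefold are governed by counts of BPS states. In genus 0, Katz
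\cite{Katz} defined these counts as virtual degrees of moduli spaces of
1-dimensional stable sheaves, and verified the prediction for contractible
curves. For projective Calabi-Yau threefolds with $H^1(\O)=0$ his conjecture is
now known. It follows from Pardon's proof of the Gromov-Witten/pairs
correspondence \cite{Pardon}, the integrality and finiteness theorems of
\cite{IP,DIW}, and Toda's wall-crossing formula \cite{Toda}; see also
\cite[Appendix C]{Koseki}. The last step uses Behrend's theorem
\cite{Behrend} that the virtual degrees are weighted Euler characteristics.

On a non-compact threefold the invariants are defined as residues for a torus
action. If the torus rescales the volume form they need not be weighted Euler
characteristics, or even integers. Bryan and Gholampour \cite{BG} studied this
situation for $Y=G\hilb(\C^3)$, with $G\subset SO(3)$ and $\C^*$ acting by
scalars. By a case by case calculation they found that Katz's invariant in
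class $\beta$ is half the number of positive roots lying over $\beta$ in the
ADE root system of $G$. This matches the Gromov-Witten invariants computed in
\cite{BG-McKay}, so the conjecture holds for these threefolds. A related
equivariant conjecture for local curves was checked in low degree in
\cite{CMT}. In this paper we prove the conjecture for all torus actions on
Calabi-Yau threefolds in the following sense.

Let $Y$ be a smooth quasi-projective threefold over $\C$ with an action of a
torus $T$. We assume that $Y$ has a nowhere vanishing algebraic 3-form on
which $T$ acts by a character. Let $L$ be an ample line bundle, let
$\beta\in H_2(Y,\Z)$ be a nonzero curve class, and let $m$ be an integer prime
to $L\cdot\beta$. We write $M^L_m(Y,\beta)$ for the moduli space of $L$-stable
sheaves $\F$ of pure dimension 1 with proper support, of class $\beta$ and with
$\chi(\F)=m$. Katz's space is the case $m=1$. These spaces carry equivariant
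virtual classes of dimension zero \cite{Thomas}, and so do the spaces
$\Mb_{0,0}(Y,\beta)$ of genus 0 stable maps \cite{Behrend-GW}.

Let $\Chow_\beta(Y)$ be the variety of compact effective 1-cycles of class
$\beta$. Whenever $k\beta'=\beta$ with $k\ge 1$, there are proper maps
\[
\pi:M^L_m(Y,\beta)\to\Chow_\beta(Y),\qquad
\pi_k:\Mb_{0,0}(Y,\beta')\to\Chow_\beta(Y).
\]
The first takes a sheaf to its cycle, and the second takes $f:C\to Y$ to
$k\cdot f_*[C]$. Throughout, homology means Borel-Moore homology with rational
coefficients, and $\mu$ is the M\"obius function. Our main result is the
following.

\begin{thm}\label{thm:main}
In $H_0^T(\Chow_\beta(Y))$ we have
\[
\pi_*[M^L_m(Y,\beta)]^{\vir}
=\sum_{k\beta'=\beta}\frac{\mu(k)}{k^3}\,
\pi_{k*}[\Mb_{0,0}(Y,\beta')]^{\vir}.
\]
\end{thm}

The proof is given in \S~\ref{sec:proof}. It needs no compactness assumption.
If $\Chow_\beta(Y)^T$ is compact, the residues of the virtual classes define
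BPS invariants $n^L_{\beta,m}(Y)$ and Gromov-Witten invariants $N_\beta(Y)$.
They are rational functions of the equivariant parameters.

\begin{cor}\label{cor:GV}
Suppose that $\Chow_\beta(Y)^T$ is compact. Then
$n_\beta(Y)=n^L_{\beta,m}(Y)$ is independent of $L$ and $m$, and the genus 0
Gopakumar-Vafa conjecture \cite[Conj.~2.3]{Katz} holds equivariantly:
\[
N_\beta(Y)=\sum_{k\beta'=\beta}\frac{1}{k^3}\,n_{\beta'}(Y).
\]
\end{cor}

Combined with \cite{BG-McKay}, this gives the root formula of \cite{BG} with no
case analysis, and for every $m$ prime to $L\cdot\beta$.

Now let $G$ be any finite subgroup of $SL(3,\C)$. Let $T\subset GL(3,\C)$ be a
torus which commutes with $G$ and contains the scalars, and let
\[
Y\to\C^3/G
\]
be a $T$-equivariant projective crepant resolution, for example
$G\hilb(\C^3)$ \cite{BKR}. In general $Y$ contains compact surfaces, and the
fixed sheaves are not isolated as they are in \cite{BG}. Root systems still
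appear, in the following way. Call a line $\ell\subset\C^3$ through the origin
an \emph{axis} if its pointwise stabilizer $G_\ell\subset G$ is nontrivial.
Then $G_\ell$ is a finite subgroup of $SL(2,\C)$, and so has an ADE root system
$R_\ell$. The fiber of $Y$ over a nonzero point of $\ell$ is the corresponding
configuration of rational curves, which gives a map
\[
c_\ell:R_\ell^+\to H_2(Y,\Z)
\]
on positive roots. Let $e_\ell$ be the index of $G_\ell$ in the setwise
stabilizer of $\ell$. Let $t_\ell$ and $\kappa$ be the weights of $T$ on $\ell$
and on $\Lambda^3\C^3$.

\begin{thm}\label{thm:roots}
The genus 0 Gopakumar-Vafa conjecture holds for $Y$ in every class $\beta$.
Moreover
\[
n_\beta(Y)=\chi\bigl(M^L_1(Y,\beta),\nu\bigr)
+\sum_{\ell}\frac{\kappa}{e_\ell\,t_\ell}\,|c_\ell^{-1}(\beta)|,
\]
where $\nu$ is the Behrend function and the sum is over the $G$-orbits of
axes.
\end{thm}

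This is proven in \S~\ref{sec:BPS}. The first term is an integer, which we do
not evaluate in closed form. The second vanishes for all but finitely many
$\beta$. It therefore determines the denominators of the Gopakumar-Vafa
invariants and their whole dependence on the torus weights.

The strategy for Theorem~\ref{thm:main} is due to Pardon \cite{Pardon}, who
built on Ionel and Parker \cite{IP}. From him we take the idea of regluing a
neighborhood of a curve along a divisor, the device of letting the deformation
depend on the cycle, and the dimension count that follows. His theorem allows
families, but it does not apply directly to Katz's spaces: their obstruction
theory uses the volume form, which his deformations need not preserve. We
reglue by volume preserving flows, and we use a construction of Jouanolou to
do so in a single holomorphic family. The only enumerative input is then the
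contribution of a $(-1,-1)$-curve. Stable pairs and wall-crossing are not
used.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We fix the coprime integers $m$ and $d=L\cdot\beta$, and work in the complex
analytic category. By a \emph{family} we mean a holomorphic submersion
$p:X\to B$ of complex manifolds with 3-dimensional fibers $X_b$, together with
a line bundle $L$ on $X$, a line bundle $\Lambda$ on $B$, and an isomorphism
\[
K_{X/B}\cong p^*\Lambda .
\]
We take $B$ connected. We do not assume that $p$ is proper.

Let $Z=Z(X/B)$ be the reduced complex space \cite{Barlet} of compact effective
1-cycles $z$ in the fibers of $p$ such that $L\cdot z=d$ and $L$ is ample on
the support $|z|$. Replacing $X$ by an open subset replaces $Z$ by an open
subset. Let $\I$ be the ideal of the reduced universal support
\[
\{(x,z): x\in|z|\}\subset X\times_BZ,
\]
and let $\cC_n$ be the subspace defined by $\I^n$. It is proper over $Z$ with
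1-dimensional fibers $\cC_{n,z}$. For $Q\subset Z$ we write $|Q|\subset X$ for
the union of the supports of the cycles in $Q$.

Let $M$ be the moduli space of stable sheaves on the fibers of $p$ with Euler
characteristic $m$ and cycle in $Z$. For $k\mid d$, let $\Mb_k$ be the stack of
genus 0 stable maps $f:C\to X_b$ with $k\cdot f_*[C]\in Z$. As in \cite{Pardon},
we need these spaces for non-algebraic $X$, so we recall their construction.

\begin{lem}\label{lem:classes}
The maps $\pi:M\to Z$ and $\pi_k:\Mb_k\to Z$ are proper. Their sources carry
virtual classes of real dimension $2\dim B$, which agree with the usual ones
for algebraic families. These classes are compatible with restriction to open
subsets of $X$, and with Gysin pullback along maps of manifolds $B'\to B$.
\end{lem}

\begin{proof}
For a holomorphic map of Hausdorff complex spaces and a coherent sheaf on its
source, the flat quotients with proper support are represented by the relative
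Douady space \cite{Pourcin}. This takes the place of the Quot scheme. For
$e\gg0$ the sheaves near a given one are quotients of
$(L^{-e})^{\oplus(ed+m)}$, and charts for $M$ are slices to the free action of
$PGL(ed+m)$ on an open subset of the Douady space. Charts for $\Mb_k$ come from
the Douady space of graphs over a versal family of nodal curves. Since
$\gcd(d,m)=1$, a monomial in the determinants of the cohomology of $\F$ and
$\F\otimes L$ has weight one for the scalars. Normalizing by it gives a
universal sheaf $\F$ on $X\times_BM$.

A pure sheaf with cycle $z$ is killed by the $d$th power of the ideal of $|z|$,
so it lives on $\cC_{d,z}$. So does a stable map lying over $z$. Over a small
open set $U\subset Z$, a power of $L$ embeds $\cC_d$ in $\P^n\times U$. This
identifies the topological spaces $\pi^{-1}(U)$ and $\pi_k^{-1}(U)$ with closed
subsets of the product of $U$ and a projective moduli space of semistable
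sheaves on, or stable maps to, $\P^n$. Here we use that a semistable sheaf with
Euler characteristic $m$ and cycle in $Z$ is stable. Properness follows.

Let $q:X\times_BM\to M$ be the projection. By Grauert's direct image theorem
$\mathbb F=Rq_*R\mathcal Hom(\F,\F)$ is perfect. By stability and Serre duality
with compact supports, the identity and the trace identify its cohomology in
degrees 0 and 3 with line bundles, compatibly with base change. Hence
$\tau^{[1,2]}\mathbb F$ is perfect of rank zero. The Atiyah class of $\F$, which
is constructed for complex spaces in \cite{BuF}, makes
$(\tau^{[1,2]}\mathbb F[1])^\vee$ a perfect obstruction theory for $M$ over $B$,
as in \cite[\S~4]{HT}. For $\Mb_k$ we use the cohomology of $f^*T_{X/B}$
together with the deformations of the domain, as in \cite{Behrend-GW}. This
theory also has rank zero. Both theories commute with base change.

Locally, either moduli space is then the zero locus of a section $s$ of a
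vector bundle $E$ on a manifold $P$ submersive over $B$, and the obstruction
theory is dual to $ds:T_{P/B}\to E$. The normal cones of these zero loci glue to
a cone $\mathfrak C$ of pure dimension $\dim B$ in the bundle stack
$\mathfrak E=[E/T_{P/B}]$ \cite{BF}. Pullback identifies the homology of the
moduli space with that of $\mathfrak E$ (see \cite[\S~3]{KV} for the homology of
stacks), and the virtual class is the class corresponding to $[\mathfrak C]$.
Compatibility with Gysin pullback is \cite[Prop.~7.2]{BF}. The gluing of the
cones and the rational equivalence used in that proposition are canonical
local constructions with normal cones, so they apply to complex spaces
unchanged.
\end{proof}

We can therefore attach to every family the class
\[
\delta(X/B)=\pi_*[M]^{\vir}-\sum_{k\mid d}\frac{\mu(k)}{k^3}\,
\pi_{k*}[\Mb_k]^{\vir}\in H_{2\dim B}(Z).
\]
It commutes with open restriction and Gysin pullback. We first show that it
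vanishes when $B$ contains enough deformations.

Let $z\in Z$ lie in $X_b$. Write $C=|z|$, let $I\subset\O_{X_b}$ be its ideal,
and let $\Theta$ be the tangent bundle of $X_b$. The volume form of $X_b$, which
is defined up to scale, identifies $\Theta$ with $\Omega^2=\Omega^2_{X_b}$. The
exterior derivative then gives a $\C$-linear map
\begin{equation}\label{equ:d}
H^1(\Omega^1/I^3\Omega^1)\to H^1(\Theta/I^2\Theta).
\end{equation}
We say that the family is \emph{regular at $z$} if the image of the
Kodaira-Spencer map $T_bB\to H^1(\Theta/I^2\Theta)$ contains the image of
(\ref{equ:d}).

\begin{lem}\label{lem:dimension}
Suppose that the family is regular at every point of an open set $U\subset Z$,
and let $S$ be an irreducible component of $U$.
\begin{enumerate}
\item[(i)] We have $\dim S\le\dim B$. If equality holds, then $S$ contains a
nonempty smooth open subset $S^\circ$ of $U$ over which the supports form a
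family of smooth curves.
\item[(ii)] If moreover these curves are isomorphic to $\P^1$, then we can
choose $S^\circ$ so that their normal bundles in the fibers are
$\O(-1)^{\oplus2}$ and $S^\circ\to B$ is a local isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z\in U$. The exterior derivative induces $\O_C$-linear maps
\begin{equation}\label{equ:symbols}
I\Omega^1/I^2\Omega^1\to\Theta|_C,\qquad
I^2\Omega^1/I^3\Omega^1\to I\Theta/I^2\Theta.
\end{equation}
At a smooth point of $C$ take coordinates $x,y,u$ with $I=(x,y)$. The first map
sends $x\,dy$, $x\,du$, $y\,du$ to a basis. Its cokernel thus has finite support,
so it is surjective on $H^1$. The map
$H^1(\Omega^1/I^3\Omega^1)\to H^1(\Omega^1/I^2\Omega^1)$ is also surjective,
because coherent sheaves on a curve have no $H^2$. Regularity now implies that
\begin{equation}\label{equ:KS}
T_bB\to H^1(C,\Theta|_C)\quad\text{is surjective.}
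\end{equation}

Let $S^\circ\subset S$ be a nonempty connected smooth open subset of $U$; we
shrink it freely. Normalizing the universal support and applying Sard's
theorem, we may assume that the normalizations $\tilde C$ of the supports form a
smooth family over $S^\circ$. After shrinking again, one of three things holds.
Either all the maps $\tilde C\to X_b$ are embeddings, or the family has two
disjoint sections with the same image in $X$, or it has a section along which
these maps fail to be immersions. Accordingly let $C'$ be $\tilde C$ itself, or
$\tilde C$ with the two points glued to a node, or $\tilde C$ with the point
pinched to an ordinary cusp. We obtain a family of maps $f:C'\to X_b$, birational
onto the supports, whose domains vary locally trivially.

Let $T_{C'}$ be the sheaf of derivations of $\O_{C'}$, and put
$\N=f^*\Theta/T_{C'}$. Let $\Def$ be the space of first order deformations of
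$(b,C',f)$ which are locally trivial on $C'$. There is an exact sequence
(cf.\ \cite[\S~3.4]{Sernesi})
\begin{equation}\label{equ:Def}
0\to H^0(\N)\to\Def\to T_bB\to H^1(\N).
\end{equation}
The last map is the composition of (\ref{equ:KS}) with the surjections
$H^1(\Theta|_C)\to H^1(f^*\Theta)\to H^1(\N)$. Since $\deg f^*\Theta=0$, we get
\[
\dim\Def=\dim B+3\chi(\O_{C'})-\chi(T_{C'}).
\]
For the smooth curve $\tilde C$ we have
$\chi(T_{\tilde C})=3\chi(\O_{\tilde C})$. A node or a cusp lowers $\chi(\O)$ by
1. Derivations of $\O_{C'}$ are vector fields on $\tilde C$ vanishing at the
points over the singularity, so a node lowers $\chi(T)$ by 2 and a cusp lowers
it by 1. In the three cases $\dim\Def$ is therefore $\dim B$, $\dim B-1$ and
$\dim B-2$.

The map $T_zS^\circ\to\Def$ is injective for general $z$. Otherwise we could
integrate its kernel to an arc in $S^\circ$ along which $b$ and the support, and
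hence the cycle, are constant. This proves (i). It also shows that, when
$\dim S=\dim B$, we may assume $T_zS^\circ=\Def$ for all $z\in S^\circ$.

Now suppose that $C\cong\P^1$, so that $\N$ is its normal bundle. Shrink $S^\circ$
until the splitting type of $\N$ is constant. Then $\N$ deforms trivially along
every vector in $\Def$. On the other hand, let
$\xi\in H^1(I\Theta/I^2\Theta)$ come from the second map in
(\ref{equ:symbols}). By regularity, some $v\in T_bB$ has a Kodaira-Spencer
cocycle near $C$ which takes values in $I\Theta$ and represents $\xi$. The
trivial local deformations of $C$ then glue to a vector of $\Def$ over $v$.
Along this vector $\N$ deforms, up to sign, by the image of $\xi$ in
$H^1(\End\,\N)$.

In the coordinates above, a quadratic form $g(x,y)$ gives a section $g\,du$ of
$I^2\Omega^1$. Its image in $\End\,\N$ is a nonzero multiple of
$g_y\partial_x-g_x\partial_y$. These images span the trace-free endomorphisms,
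and $H^1(\O_C)=0$, so the classes $\xi$ surject onto $H^1(\End\,\N)$. We conclude
that $H^1(\End\,\N)=0$. As $\N$ has rank 2 and degree $-2$, it is
$\O(-1)^{\oplus2}$. Finally (\ref{equ:Def}) gives $T_zS^\circ\cong T_bB$.
\end{proof}

The next lemma is a form of the familiar principle that tensoring by flat line
bundles kills the contribution of a curve of positive genus. We prove it by the
cosection argument of Kiem and Li \cite{KL}.

\begin{lem}\label{lem:genus}
Let $z=kC\in Z$, where $C$ is a smooth connected curve of positive genus. Then
$\delta(X/B)$ vanishes on a neighborhood of $z$.
\end{lem}

\begin{proof}
No genus 0 stable map lies over $z$, and by properness none lies over a
neighborhood of $z$. It remains to treat $[M]^{\vir}$.

Shrink the family so that $\Lambda$ is trivial and $X$ retracts onto $C$. Since
$H^1(C,\C)$ surjects onto $H^1(\O_C)$, there is a class $\theta\in H^1(\O_X)$
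with $\theta|_C\neq0$. On the obstruction sheaf $\Ob=\mathcal Ext^2_q(\F,\F)$
define
\[
\sigma:\Ob\to\O_M,\qquad \sigma(o)=\int\tr(o)\cup\theta .
\]
Here the trace is taken with supports in $\supp\F$, and we integrate over the
fibers against the volume form.

Let $F$ be a stable sheaf with cycle $z$. The quotient of $F|_C$ by its torsion
is a vector bundle on $C$ of some rank $r\geq1$. Taking the trace on this bundle
gives a map $\End\,F\to\O_C$, which sends $\theta\cdot\mathrm{id}_F$ to
$r\,\theta|_C\ne0$. Thus $\theta\cdot\mathrm{id}_F$ is nonzero in
$H^1(\End\,F)\subset\Ext^1(F,F)$, and by Serre duality $\sigma$ is surjective at
$F$. Since $\pi$ is proper, $\sigma$ is surjective over a neighborhood of $z$. We
restrict to this neighborhood.

We claim that $\sigma$ vanishes on the support of $\mathfrak C$. Take a chart
$M=\{s=0\}\subset P$ as in Lemma~\ref{lem:classes}, with $E$ trivialized, and
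lift $\sigma$ to $\tilde\sigma:E\to\O_P$. The map $T_P|_M\to\Ob$ induced by $ds$
factors through the pullback of $T_B$. It sends a vector field $v$ on $B$ to the
obstruction to deforming $\F$ along $v$. This obstruction is the contraction of
the Kodaira-Spencer class of $v$ with the relative Atiyah class of $\F$
\cite{BuF,HT}. The trace of that Atiyah class lies in
\[
H^1_{\supp\F}(X\times_BM,\Omega^1_{X/B}),
\]
which is zero because $\supp\F$ has codimension 2 in every fiber of $q$. Hence
$\tilde\sigma(ds)$ vanishes modulo the ideal of $M$.

Up to scale, a nonzero vector $o$ in the normal cone of $M$ in $P$ is the
leading coefficient of $s(\gamma(t))=t^jo+\cdots$ for an arc $\gamma$ in $P$, with
$j\ge1$. The ideal of $M$ pulls back to $(t^j)$, while $\tilde\sigma(ds)$ pulls
back to $(jt^{j-1}\sigma(o)+\cdots)\,dt$. So $\sigma(o)=0$, as claimed.

Therefore $[\mathfrak C]$ is pushed forward from the kernel of the surjection
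$\sigma:\mathfrak E\to M\times\C$. On the homology of $M$ this pushforward is
multiplication by the Euler class of the trivial line bundle, which is zero.
\end{proof}

\begin{lem}\label{lem:regular}
If the family is regular at every point of an open set $U\subset Z$, then
$\delta(X/B)$ vanishes on $U$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:dimension} we have $\dim U\le\dim B$. So $\delta(X/B)|_U$ is a
locally finite linear combination of the components $S$ of dimension $\dim B$,
and the coefficient of $S$ can be computed near any $z\in S^\circ$. The curve
$C=|z|$ is smooth. If it is disconnected then $z$ lies outside the closed images
of $\pi$ and the $\pi_j$, and the coefficient is zero. If it is connected of
positive genus we apply Lemma~\ref{lem:genus}.

In the remaining case we may assume that $z=kC$, that $C\subset X_b$ is a
$(-1,-1)$-curve, and that $Z\to B$ is a local isomorphism at $z$. Pulling back
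to the point $b$ shows that the coefficient is the degree of $\delta(X_b)$ at the
isolated cycle $z$. By \cite{Grauert}, a neighborhood of $C$ in $X_b$ is
isomorphic to a neighborhood of the zero section in $\O(-1)^{\oplus2}$.

There the ideal of $C$ is generated by global functions, and these act on a
stable sheaf by scalars. So a stable sheaf with cycle $kC$ is a stable bundle of
rank $k$ on $\P^1$. There is none if $k>1$. If $k=1$ there is exactly one, and it
has $\Ext^1=\Ext^2=0$. On the other side, the degree $i$ covers of $C$ contribute
$1/i^3$, by the Aspinwall-Morrison formula \cite{Manin,Voisin}. The stable maps
thus contribute
\[
\sum_{j\mid k}\frac{\mu(j)}{j^3}\cdot\frac{1}{(k/j)^3}
=\frac1{k^3}\sum_{j\mid k}\mu(j),
\]
which is also 1 for $k=1$ and 0 for $k>1$.
\end{proof}

We now deduce the theorem, using Lemma~\ref{lem:reglue} below to enlarge a
given family to a regular one.

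\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a linearization of $L$, write $T=(\C^*)^\rho$, and put
\[
W=(\C^{n+1}\setminus0)^\rho,\qquad B=W/T,\qquad X=Y\times_TW.
\]
Then $X\to B$ is a quasi-projective family, with $\Lambda$ given by the character
of the volume form. Its cycle space $Z$ is homeomorphic to the quasi-projective
variety $\Chow(Y)\times_TW$, where $\Chow(Y)$ parametrizes all cycles of degree
$d$. For $n\gg0$ we have $H_0^T(\Chow(Y))=H_{2\dim B}(Z)$ by definition
\cite{EG}, and the equivariant virtual classes become the virtual classes of the
family. So we must show that $\delta=\delta(X/B)$ is zero.

Embed $X$ in a projective space. Containing a given curve imposes at least $e+1$
conditions on hypersurfaces of degree $e$. Hence a general hypersurface section
$D\subset X$ of degree $e>\dim Z$ meets every component of every cycle in $Z$ in
a finite nonempty set.

Embed $Z$ as a closed subvariety of a smooth irreducible quasi-projective variety
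$P$. By \cite[Lemme 1.5]{Jouanolou} there is a bundle of affine spaces
$g:J\to P$ whose total space is an affine variety. The family
$X\times J\to B\times J$ has cycle space $Z\times J$ and class
$\delta\times[J]$. Consider
\[
\Gamma=\{(z,y)\in Z\times J: z=g(y)\}\cong g^{-1}(Z).
\]
The set $|\Gamma|$ is a closed subvariety of $X\times J$, proper over $J$, and
each of its nonempty fibers is the support of a single cycle. Thus
$|\Gamma|\cap(D\times J)$ is finite over $J$, and so is affine. A closed Stein
subspace of a complex space has a Stein open neighborhood \cite{Siu}, so this
intersection has one in $X\times J$.

Lemma~\ref{lem:reglue} therefore applies to the divisor $D\times J$ and any
compact set $Q\subset\Gamma$. We apply Lemma~\ref{lem:regular} to the enlarged
family and pull back to $B\times J$. This shows that $\delta\times[J]$ vanishes on
a neighborhood of $Q$ in $Z\times J$.

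The subset $\Gamma$ is the preimage of the diagonal under
$Z\times J\to P\times P$. Cap product with the Thom class of the diagonal commutes
with open restriction, and takes $\delta\times[J]$ to
$g^*\delta\in H_*(\Gamma)$. So $g^*\delta$ vanishes near every compact subset of
$\Gamma$. Since $H_*(\Gamma)$ is dual to cohomology with compact supports,
$g^*\delta=0$. Pullback along a bundle of affine spaces is an isomorphism, and
hence $\delta=0$.
\end{proof}

It remains to construct the enlargement.

\begin{lem}\label{lem:reglue}
Let $X\to B$ be a family and let $Q\subset Z$ be compact. Let $D\subset X$ be an
effective divisor meeting every component of every cycle in $Q$ in a finite
nonempty set, and suppose that $D\cap|Q|$ lies in a Stein open set $O\subset X$.
Then there are a polydisc $\Delta$ and a family $X'\to B\times\Delta$ such that
\begin{enumerate}
\item[(i)] the restriction of $X'$ to $B\times0$ is an open neighborhood of $|Q|$
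in $X$;
\item[(ii)] $X'$ is regular at every point of a neighborhood of $Q$ in
$Z(X'/B\times\Delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with a bound on the thickness of the universal support which will
survive the enlargement. Let $z\in Q$ lie in $X_b$, let $x\in|z|$, and let $j$ be
the multiplicity of the cycle $z$ at $x$. For a general local coordinate $u$ at
$x$, every cycle $z'$ close to $z$ is, near $x$, a branched cover of degree $j$
of a disc in the $u$-line. In particular the multiplicity is upper
semicontinuous, so it is bounded on $Q$ by some integer $a$.

Let $g$ be a holomorphic germ on $X$ at $x$ which vanishes on $|z|$. For $y$ near
$x$, let $y_1,\dots,y_j$ be the points of $z'$ near $x$ with $u(y_i)=u(y)$,
counted with multiplicity. The function
\[
(y,z')\mapsto\prod_{i=1}^j\bigl(g(y)-g(y_i)\bigr)
\]
is holomorphic, by the definition of an analytic family of cycles. It lies in
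$\I$, and it restricts to $g^j$ at $z'=z$. In characteristic zero the $j$th powers
of the elements of an ideal generate its $j$th power. If $I$ is the ideal of
$|z|$ in $X_b$, we obtain
\begin{equation}\label{equ:thickness}
I^a\subset\I\cdot\O_{X_b}\subset I.
\end{equation}
The same argument proves (\ref{equ:thickness}), with the same $a$, for any other
family having the same fiber near $|z|$.

Next we choose the vector fields. Put
$\cP=\Omega^1_{X/B}\otimes p^*\Lambda^{-1}$. The fiberwise exterior derivative
takes a section $\eta$ of $\cP$ to a section $d\eta$ of
\[
\Omega^2_{X/B}\otimes p^*\Lambda^{-1}\cong T_{X/B},
\]
and the flow of $d\eta$ preserves the volume forms on the fibers. A section $\eta$
of $\cP$ on $O\setminus D$ is a \v Cech cocycle for the cover
$\{O,X\setminus D\}$ of a neighborhood of $|Q|$. We write $[\eta]$ for its class.

For $z\in Q$ the divisor $D$ is ample on the compact curve $\cC_{3a,z}$, so
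$H^1(\cC_{3a,z},\cP(eD))=0$ for $e\gg0$. On this curve the map $\cP\to\cP(eD)$ has
kernel and cokernel of finite length. Hence every class in
$H^1(\cC_{3a,z},\cP)$ is the coboundary of a section of the cokernel. As $O$ is
Stein, such a section lifts to $H^0(O,\cP(eD))$. So the classes $[\eta]$ span
$H^1(\cC_{3a,z},\cP)$.

These groups are the fibers of a coherent sheaf on $Z$, because the first direct
image along a proper map with 1-dimensional fibers is right exact. By Nakayama's
lemma and the compactness of $Q$, finitely many sections
$\eta_1,\dots,\eta_r$ span them for all $z\in Q$. Put $\xi_i=d\eta_i$.

Now we reglue. Choose a continuous function $h:X\to[0,\infty)$ with zero set $D$,
scaled so that $|Q|\cap\{h\le4\}\subset O$. Choose a relatively compact open
neighborhood $X_0$ of $|Q|$ with $\overline{X}_0\cap\{h\le4\}\subset O$. For
$\epsilon$ in a small polydisc $\Delta\subset\C^r$, the maps
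\[
\phi_{i,\epsilon}=\exp(\epsilon_1\xi_1)\circ\dots\circ\exp(\epsilon_i\xi_i),
\qquad 0\le i\le r,
\]
and their inverses are defined on a fixed neighborhood of the compact set
$\overline{X}_0\cap\{1\le h\le4\}$, and change $h$ by less than $1/2$ there. Write
$\phi_\epsilon=\phi_{r,\epsilon}$ and
\[
X_{\mathrm{in}}=X_0\cap\{h<3\},\qquad X_{\mathrm{out}}=X_0\cap\{h>2\}.
\]
We glue $X_{\mathrm{in}}\times\Delta$ to $X_{\mathrm{out}}\times\Delta$ by
identifying $(x,\epsilon)$ with $(\phi_\epsilon(x),\epsilon)$ whenever $h(x)>1$
and $\phi_\epsilon(x)\in X_{\mathrm{out}}$. Such points have $h(x)>3/2$, so the
graph of the identification is closed. The result is therefore a Hausdorff
manifold $X'$, submersive over $B\times\Delta$, which restricts to $X_0$ at
$\epsilon=0$.

The gluing preserves the isomorphism $K_{X/B}\cong p^*\Lambda$. On the Stein
manifold $O$ the bundle $L$ has a holomorphic connection. This lifts the flows to
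$L$, and so extends $L$ to $X'$. We have a family satisfying (i).

At any point of $B\times\Delta$, the Kodaira-Spencer class of
$\partial/\partial\epsilon_i$ is represented on the overlap of the two pieces by
\[
\frac{\partial\phi_\epsilon}{\partial\epsilon_i}\circ\phi_\epsilon^{-1}
=(\phi_{i-1,\epsilon})_*\xi_i=d\eta_i',
\qquad\text{where }\ \eta_i'=(\phi_{i-1,\epsilon})_*\eta_i .
\]
The second equality holds because the flows preserve the volume forms. The
cocycles $\eta'_i$ define classes on $X'$ which restrict to $[\eta_i]$ at
$\epsilon=0$.

Let $Z'$ be the cycle space of $X'$, and let $\cC'_3\to Z'$ be defined by the cube
of the ideal of its universal support. For $z\in Q$, (\ref{equ:thickness}) applied
to both families shows that $\cC'_{3,z}$ is a closed subspace of $\cC_{3a,z}$. So
the classes $[\eta_i']$ span $H^1(\cC'_{3,z},\cP)$. By Nakayama's lemma they span
$H^1(\cC'_{3,z'},\cP)$ for all $z'$ in a neighborhood of $Q$ in $Z'$. This group
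surjects onto the source of (\ref{equ:d}) for $z'$. The image of (\ref{equ:d}) is
thus spanned by the Kodaira-Spencer classes $[d\eta'_i]$, which proves (ii).
\end{proof}

\section{BPS invariants}\label{sec:BPS}

Let $V$ be a $T$-variety with compact fixed locus. By the localization theorem,
$H^T_*(V^T)\to H_*^T(V)$ becomes an isomorphism over the field of rational
functions in the equivariant parameters. Inverting it and pushing forward to a
point defines an integral on $H_*^T(V)$, which commutes with proper pushforward.
For a virtual class this integral is the residue of \cite{GP}. We set
\[
n^L_{\beta,m}(Y)=\int[M^L_m(Y,\beta)]^{\vir},\qquad
N_\beta(Y)=\int[\Mb_{0,0}(Y,\beta)]^{\vir}.
\]
For $m=1$ the first is the definition used in \cite{BG}.

\begin{proof}[Proof of Corollary \ref{cor:GV}]
If $k\beta'=\beta$, then multiplication by $k$ identifies $\Chow_{\beta'}(Y)^T$
with a closed subset of $\Chow_\beta(Y)^T$. So all the integrals below are
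defined. Integrating Theorem~\ref{thm:main} gives
\[
n^L_{\beta,m}(Y)=\sum_{k\beta'=\beta}\frac{\mu(k)}{k^3}N_{\beta'}(Y).
\]
The right hand side does not involve $L$ or $m$, and M\"obius inversion gives the
stated formula.
\end{proof}

From now on $Y\to\C^3/G$ and $T$ are as in Theorem~\ref{thm:roots}, and
$M=M^L_1(Y,\beta)$. An irreducible compact curve in $Y$ maps to a point of
$\C^3/G$. If the curve is $T$-invariant, that point is the origin. Hence
$\Chow_\beta(Y)^T$ is compact, and the first assertion of
Theorem~\ref{thm:roots} follows from Corollary~\ref{cor:GV}.

Global functions act on a stable sheaf by scalars, so $M$ is the relative moduli
space of the projective morphism $Y\to\C^3/G$. In particular $M$ is proper over
$\C^3/G$. Let $M_0$ be its fiber over the origin. For an axis $\ell$, let
$A_\ell\cong\C^*$ be the image of $\ell\setminus0$ in $\C^3/G$.

\begin{prop}\label{prop:ends}
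The scheme $M\setminus M_0$ is a smooth curve. It is the disjoint union, over the
$G$-orbits of axes, of finite \'etale covers of $A_\ell$ of degree
$|c_\ell^{-1}(\beta)|$.
\end{prop}

\begin{proof}
The resolution is an isomorphism away from the origin and the curves $A_\ell$. Let
$v\in\ell\setminus0$, and let $H$ be the $G_\ell$-invariant complement of $\ell$.
The action of the scalars gives a map
\[
\C^*\times(v+H)/G_\ell\to\C^3/G
\]
which is \'etale along $\C^*\times v$. By equivariance $Y$ pulls back there to a
product $\C^*\times S$. The surface $S$ is a crepant resolution of the singularity
$H/G_\ell$, so it is the minimal resolution. Stable sheaves on the product are
pushed forward from the slices.

Let $F$ be a stable sheaf on $S$ with proper support, $\chi(F)=1$ and class
$\alpha$. By Riemann-Roch and Serre duality
\[
-\alpha^2=\chi(F,F)=2-\dim\Ext^1_S(F,F).
\]
The intersection form is even and negative definite, so $\alpha$ is a positive
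root and $\Ext^1_S(F,F)=0$. Two such sheaves of the same class have
$\chi(F,F')=2$, so there is a nonzero map between them and they are isomorphic.

Conversely, regard a positive root $\alpha$ as a divisor on $S$. Then
$\chi(\O_\alpha)=1$. Every proper pure quotient of $\O_\alpha$ is $\O_{\alpha'}$ for
some $0<\alpha'<\alpha$, and $\chi(\O_{\alpha'})=-(\alpha')^2/2\ge1$. So
$\O_\alpha$ is stable (compare \cite[\S~2]{BG}).

The points of $M$ over $v$ therefore correspond to $c_\ell^{-1}(\beta)$. Each
moves with the slice and has a 1-dimensional tangent space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:roots}]
It remains to prove the formula. Embed $M$ equivariantly as a closed subscheme of
a smooth variety $P$. Serre duality makes the obstruction theory symmetric, with
obstruction sheaf $\Omega_M\otimes\C_\kappa$, where $\C_\kappa$ is the
representation of weight $\kappa$. The virtual class is the intersection of an
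invariant cone in $\Omega_P|_M\otimes\C_\kappa$ with the zero section.

By \cite[\S\S~1 and 4]{Behrend}, the cycle of this cone is a sum
$\sum a_i[T^*_{V_i}P]$ of conormal varieties of irreducible closed subvarieties
$V_i\subset M$, and
\begin{equation}\label{equ:nu}
\nu=\sum_i(-1)^{\dim V_i}a_i\Eu_{V_i},
\end{equation}
where $\Eu$ is the local Euler obstruction. Every generically reduced component of
$M$ occurs with $a_i=1$. The $V_i$ are $T$-invariant because $T$ is connected.

Let $V$ be one of them, with Nash blowup $\hat V$ and Nash tangent bundle $\cT$.
The conormal variety of $V$ is the birational image of the kernel of
$\Omega_P|_{\hat V}\to\cT^*$. Its contribution to $n_\beta(Y)$ is therefore
\begin{equation}\label{equ:Nash}
\int_{\hat V}e(\cT^*\otimes\C_\kappa).
\end{equation}
We evaluate this in two cases.

\begin{itemize}
\item \emph{Contribution of $V\subset M_0$:} Here $V$ is compact, so
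(\ref{equ:Nash}) is a constant and can be computed non-equivariantly. It is
$(-1)^{\dim V}$ times the degree of the Chern-Mather class of $V$. By
\cite{MacPherson} this equals $(-1)^{\dim V}\chi(V,\Eu_V)$.

\item \emph{Contribution of $V\not\subset M_0$:} By
Proposition~\ref{prop:ends}, $V$ is the closure of a connected cover of some
$A_\ell$, say of degree $s$. Every such closure occurs, with coefficient 1. Since
$M$ is proper over $\C^3/G$, the normalization of $V$ is an affine line, with
tangent weight
\[
w=e_\ell\,t_\ell/s
\]
at the origin. It dominates $\hat V$. Let $j$ be the multiplicity of $V$ at the
image of the origin, so that $\chi(V,\Eu_V)=j$. The map from the tangent bundle
of the affine line to $\cT$ vanishes to order $j-1$ at the origin, so $\cT$ has
weight $jw$ there. Thus (\ref{equ:Nash}) equals
\[
\frac{\kappa-jw}{w}=-\chi(V,\Eu_V)+\frac{\kappa\,s}{e_\ell\,t_\ell}.
\]
\end{itemize}

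Summing with the coefficients $a_i$, the Euler characteristic terms add up to
$\chi(M,\nu)$ by (\ref{equ:nu}). For a fixed axis the degrees $s$ add up to
$|c_\ell^{-1}(\beta)|$. This gives the formula.
\end{proof}

We end with three examples for the action of the scalars, where
$\kappa/t_\ell=3$. The groups are the icosahedral group, Klein's simple group of
order 168, and the cyclic group generated by
$\operatorname{diag}(\zeta,\zeta,\zeta^{-2})$, where $\zeta$ has order $6n$ and
$n\ge2$.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$G$ & axes $(R_\ell,e_\ell)$ & $\sharp$ of $\beta$ with $n_\beta\notin\Z$
& $n_\beta$ mod $\Z$\\ \hline
icosahedral & $(A_1,2),\ (A_2,2),\ (A_4,2)$ & $4$ & $1/2$\\ \hline
Klein & $(A_2,2),\ (A_3,2)$ & $3$ & $1/2$\\ \hline
cyclic & $(A_1,3n)$ & $1$ & $1/n$\\ \hline
\end{tabular}
\end{center}

In the first two rows the setwise stabilizer of each axis inverts $G_\ell$, so the
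monodromy along $A_\ell$ reverses the Dynkin diagram. Two roots exchanged by it
have the same class, and together they contribute an integer. The fixed positive
roots have distinct classes, as one sees by intersecting with the non-compact
exceptional divisors. There are $\lceil r/2\rceil$ of them in type $A_r$, and each
contributes $3/2$. The first row agrees with the four half-integral invariants
found in \cite{BG}. The last row shows that, for subgroups of $SL(3,\C)$, every
denominator occurs.

\end{document}
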